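\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,titlesec}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}
\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\corr}{\operatorname{corr}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\begin{center}\Large\bfseries\scshape An Inverse Theorem for Directional Gowers\\ Uniformity Norms of Order Three\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
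Let $H_1,H_2,H_3$ be subspaces of a finite-dimensional vector space over $\F_p$. The directional Gowers norm $\|\cdot\|_{\U(H_1,H_2,H_3)}$ is defined like the $\U^3$ norm, except that the $i$th derivative is taken along $H_i$. Norms of this kind control multidimensional configurations, and the problem of finding their inverse theory goes back to Austin. We solve this problem, qualitatively, for every triple of subspaces and in every characteristic. In particular, a bounded function on $\F_p^n\times\F_p^n$ is large in the norm that controls axis-parallel squares if and only if it correlates with a function $a(x)b(y)c(x-y)\omega^{B(x,y)}$, where $a,b,c$ are bounded and $B$ is bilinear.
\end{abstract}

\section{Introduction}

Let $G$ be a finite-dimensional vector space over $\F_p$ and let $H_1,\dots,H_k$ be subspaces of $G$. Write $\partial_af(x)=f(x+a)\overline{f(x)}$. The \emph{directional Gowers uniformity norm} of $f\colon G\to\mathbb C$ is defined by
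\[\|f\|_{\U(H_1,\dots,H_k)}^{2^k}=\ex_{x\in G,\,a_1\in H_1,\dots,a_k\in H_k}\partial_{a_1}\cdots\partial_{a_k}f(x),\]
and we call $k$ its \emph{order}. If every $H_i$ equals $G$, this is the norm $\U^k$ of Gowers~\cite{Gowers}. If $G$ is the direct sum of the $H_i$, it is the box norm. In general these norms do for multidimensional configurations what $\U^k$ does for arithmetic progressions. For example, the number of squares
\[(x,y),\quad(x+d,y),\quad(x,y+d),\quad(x+d,y+d)\]
in a subset of $\F_p^n\times\F_p^n$ is controlled by the norm with directions $(a,0)$, $(0,a)$ and $(a,a)$. An \emph{inverse theorem} describes the functions with values in $\D=\{z\colon|z|\le1\}$ whose norm is large.

For the norms $\U^k$ much is known. The inverse theorem for $\U^3$ is due to Green and Tao~\cite{GT} and Samorodnitsky~\cite{Sam}, and the general one to Bergelson, Tao and Ziegler~\cite{BTZ,TZ}. When $p\ge k$, Gowers and Mili\'cevi\'c~\cite{GM} made it quantitative, and Mili\'cevi\'c~\cite{Mqp} has since obtained quasipolynomial bounds. Green and Peluse~\cite{GP} recently proved polynomial bounds for $\U^4$. These quantitative arguments produce an approximately symmetric multilinear form, which has to be made exactly symmetric. In low characteristic Tidor~\cite{Tidor} did this for trilinear forms, while Mili\'cevi\'c~\cite{Msym} showed that it can be impossible in four variables. He later overcame the difficulty for $\U^5$ and $\U^6$ over $\F_2$~\cite{M56}, and observed there that a quantitative form of the argument of~\cite{TZ} would call for an understanding of directional norms.

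For directional norms, even the qualitative question is largely open.

\begin{problem}[Austin~\cite{Austin}]\label{problem}
Describe the functions $f\colon G\to\D$ with $\|f\|_{\U(H_1,\dots,H_k)}\ge\delta$.
\end{problem}

Austin~\cite{Austin} analysed the extremal case $\delta=1$ by means of group cohomology. Mili\'cevi\'c~\cite{Mdir} treated the norms $\U(G_1,\dots,G_r,G,\dots,G)$ with $G=G_1\oplus\dots\oplus G_r$. Peluse~\cite{Peluse} obtained reasonable bounds for sets without L-shapes by working with directional norms that can be analysed one line at a time. None of these results covers the norm that controls squares, and as far as we know no inverse theorem was available for it, with any bounds. The closest result is ergodic-theoretic: Austin~\cite{AustinErg} showed that, after passing to an extension, three directions in a $\mathbb Z^2$-system are governed by the three invariant factors and a two-step pro-nilsystem. We know of no way to deduce a finitary statement from this.

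In this paper we solve Problem~\ref{problem} for all norms of order three. Put $e(\theta)=e^{2\pi i\theta}$ and $\omega=e(1/p)$. A map into $\mathbb R/\mathbb Z$ is \emph{quadratic} if all its third differences vanish, so non-classical polynomials are allowed. Indices $i,j\in\{1,2,3\}$ are read modulo $3$. An \emph{obstruction} is a function
\[\Psi=e(Q)\prod_{i=1}^3u_i\,\omega^{L_i},\]
where
\begin{itemize}
\item $u_i\colon G\to\D$ is constant on each coset of $H_i$,
\item $L_i\colon G\to\F_p$ is affine on each coset of $H_{i+1}+H_{i+2}$,
\item $Q\colon G\to\mathbb R/\mathbb Z$ is quadratic on each coset of $H_1+H_2+H_3$.
\end{itemize}

\begin{theorem}\label{main}
For every prime $p$ and every $\delta>0$ there is $c>0$ with the following property. Let $H_1,H_2,H_3$ be any subspaces of a finite-dimensional vector space $G$ over $\F_p$. If $f\colon G\to\D$ satisfies $\|f\|_{\U(H_1,H_2,H_3)}\ge\delta$, then $|\ex_xf(x)\Psi(x)|\ge c$ for some obstruction $\Psi$.
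\end{theorem}

By convexity we may take $|u_i|=1$. Then $\partial_{a_1}\partial_{a_2}\partial_{a_3}\Psi=1$ whenever $a_i\in H_i$, which gives the converse inequality $|\ex f\Psi|\le\|f\|_{\U(H_1,H_2,H_3)}$. Thus a bounded function has large norm exactly when it correlates with a bounded function of norm one. For three directions in the plane the theorem reads as follows.

\begin{theorem}\label{plane}
Let $H_1,H_2,H_3\le\F_p^n\times\F_p^n$ consist of the vectors $(a,0)$, $(0,a)$ and $(a,a)$, respectively. If $f\colon\F_p^n\times\F_p^n\to\D$ satisfies $\|f\|_{\U(H_1,H_2,H_3)}\ge\delta$, then there are functions $a,b,c\colon\F_p^n\to\D$ and a bilinear form $B$ such that
\[\Big|\ex_{x,y}f(x,y)\,a(x)b(y)c(x-y)\,\omega^{B(x,y)}\Big|\ge\Omega_{p,\delta}(1).\]
\end{theorem}

The bilinear form cannot be omitted, as we check at the end of the paper. Theorem~\ref{main} also applies to every four-point configuration.

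\begin{corollary}\label{patterns}
Let $M_1,M_2,M_3\colon\F_p^n\to G$ be linear maps with images $H_1,H_2,H_3$. Suppose that $f_0,\dots,f_3\colon G\to\D$ satisfy $|\ex_{x,d}f_0(x)\prod_{i=1}^3f_i(x+M_id)|\ge\delta$. Then $f_0$ has correlation $\Omega_{p,\delta}(1)$ with an obstruction.
\end{corollary}

Our proof uses compactness and gives no explicit value of $c$. Problem~\ref{problem} remains open for general norms of order four or more.

\head{Proof overview.} We regard $f(x_1+x_2+x_3)$ as a function on $H_1\times H_2\times H_3$. It has large box norm, so it correlates with products of three functions of two variables. It is also invariant under a large group $V$ of translations, and the task is to make the product invariant too. As in~\cite{Msym}, there is a real obstacle to turning an approximate symmetry into an exact one. Here we can identify it: it is a circle-valued $2$-cocycle on $V$.

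In an ultraproduct, the structured part of the function is described by a tensor depending on the point. On a suitable product set this tensor is nearly constant, so translations act through the symmetry group $K$ of one finite-dimensional trilinear form. The main observation is that this action splits into three commuting parts, each depending on one variable only. Each part is an action up to a scalar, and the scalars form an approximate $2$-cocycle, now with small error. We correct it to an exact cocycle, which is a bilinear form up to a coboundary. No Freiman-type theorem and no earlier inverse theorem is used.

Several ideas come from earlier work. The ultraproduct framework is that of Elek and Szegedy~\cite{ES}, and its use for uniformity norms goes back to Szegedy~\cite{Szegedy}. Comparing the structured part with its translates is suggested by Hoover's uniqueness theorem for exchangeable arrays (see~\cite{Kallenberg}). Cocycles that hold up to scalars are familiar from the Conze--Lesigne equation (see~\cite{HK,AustinErg}). Our correction lemmas follow Blum, Luby and Rubinfeld~\cite{BLR} and Kazhdan~\cite{Kazhdan}, and Lemma~\ref{regularity} is a simple relative of Green's regularity lemma~\cite{Green}.

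\section{Preliminaries}

The prime $p$ is fixed throughout. In this section we restate the problem in terms of box norms and collect lemmas on approximate homomorphisms, uniform sets and symmetries of tensors.

\head{Invariant functions.} Let $X=X_1\times X_2\times X_3$ be a product of finite-dimensional vector spaces. Let $V\le X$ be a subspace with $V\cap X_i=0$ for each $i$. For $t\in V$ and $x_i\in X_i$ we write $x_i+t$ for $x_i+t_i$. This action of $V$ on $X_i$ need not be free or transitive. \emph{Invariant} means invariant under $V$.

A \emph{$V$-obstruction} is the pullback to $X$ of an obstruction on $X/V$, taken with respect to the images $H_i$ of the $X_i$. Explicitly, it is a function $e(Q)\prod_iu_i\omega^{L_i}$ in which $Q,u_i,L_i$ are invariant, $Q$ is quadratic, $u_i\colon X\to\D$ does not depend on $x_i$, and $L_i$ is affine in $(x_{i+1},x_{i+2})$ for each fixed $x_i$. Let $\corr_V(F)$ be the maximum of $|\ex F\Psi|$ over all $V$-obstructions $\Psi$.

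\begin{lemma}\label{subspace}
If $F$ is $V$-invariant and $U\le V$ has codimension $d$, then $\corr_U(F)\le p^{6d}\corr_V(F)$.
\end{lemma}

\begin{proof}
Write $V=U\oplus C$ and choose a linear map $\varphi\colon X\to C$ that vanishes on $U$ and is the identity on $C$. Given a $U$-obstruction $\Psi$ and $z\in C$, put $\Psi_z(x)=\Psi(x-\varphi(x)+z)$. Then $\ex F\Psi=\ex_z\ex F\Psi_z$, and the factors of $\Psi_z$ are functions on $X/V$. The quadratic factor is still quadratic. Each of the other six factors should be constant, or an affine phase, on the cosets of some subspace $H\le X/V$. It has this property on the cosets of a subspace $H'\le H$ of codimension at most $d$, as one sees by translating within $\ker\varphi$.

Extend the quotient map $H\to H/H'$ to a linear map $\beta$ on $X/V$. A level set of $\beta$ meets each coset of $H$ in one coset of $H'$. Hence, on each of the at most $p^d$ level sets, our factor agrees with a function of the required kind. The indicator of a level set is an average of affine phases, which can be absorbed into $e(Q)$.
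\end{proof}

\head{Approximate homomorphisms.} From now on objects depend on a parameter $m\to\infty$ unless we call them \emph{fixed}. The notation $o(1)$, $O(1)$ refers to $m$, and we pass to subsequences freely. For random elements of a metric space, $a\approx b$ means that their mean distance is $o(1)$. Compact groups carry bi-invariant metrics. We use two simple principles without comment.
\begin{itemize}
\item In a fixed compact space, an approximate solution of a continuous equation is close to an exact solution.
\item If $h(a,b)\approx h(a',b)$, where $a,a'$ are independent and identically distributed given $b$, then $h(a,b)\approx h'(b)$ for some function $h'$. One chooses the best $a'$ for each $b$.
\end{itemize}
In the next three lemmas the variables are independent and uniform in $V$.

\begin{lemma}\label{correction}
Let $\rho$ map $V$ into a group with a bi-invariant metric $d$, and suppose that $\ex_{s,t}d(\rho(s+t),\rho(t)\rho(s))\le\varepsilon$. Then there is a map $\rho'$ with $\ex_sd(\rho'(s),\rho(s))\le3\varepsilon$ and $d(\rho'(s+t),\rho'(t)\rho'(s))\le6\varepsilon$ for all $s,t$.
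\end{lemma}

\begin{proof}
Fix $s$ and put $\rho_r(s)=\rho(s+r)\rho(r)^{-1}$. Comparing $\rho(s+r+r')$ with $\rho(s+r)\rho(r')$, and $\rho(r+r')$ with $\rho(r)\rho(r')$, gives $\ex_{r,r'}d(\rho_{r+r'}(s),\rho_r(s))\le2\varepsilon$. Since $r$ and $r+r'$ are independent, we can choose $\rho'(s)$ with $\ex_rd(\rho'(s),\rho_r(s))\le2\varepsilon$. The first conclusion follows from the hypothesis, and the second from $\rho_{s+r}(t)\rho_r(s)=\rho_r(s+t)$.
\end{proof}

\begin{lemma}\label{hom}
Let $\Lambda$ be a fixed compact Lie group and let $\rho\colon V\to\Lambda$ satisfy $\rho(s+t)\approx\rho(t)\rho(s)$. Then $\rho\approx\rho_0$ for a homomorphism $\rho_0$ whose kernel has codimension $O(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{correction} we may assume that the error is $o(1)$ uniformly in $s,t$. Then $\rho(t)^p$ is uniformly within $o(1)$ of $1$. Fix $\varepsilon>0$ such that $1$ is the only solution of $g^p=1$ with $d(g,1)\le3\varepsilon$. By compactness, $d(\rho(t),1)\le3\varepsilon$ forces $d(\rho(t),1)=o(1)$, uniformly. Hence $U=\{t\colon d(\rho(t),1)\le\varepsilon\}$ is a subspace. Cover $\Lambda$ by $O(1)$ sets of diameter $\varepsilon/2$. Two vectors with images in the same set differ by an element of $U$, so $U$ has index $O(1)$. On a complement of $U$, which has bounded size, $\rho$ is within $o(1)$ of a homomorphism. Extend this homomorphism trivially on $U$.
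\end{proof}

\begin{lemma}\label{cocycle}
Let $\mu$ map $V\times V$ to the unit circle and satisfy $\mu(r,s)\mu(r+s,t)\approx\mu(s,t)\mu(r,s+t)$. Then there are a bilinear form $B$ and a circle-valued function $\theta$ with
\[\mu(s,t)\approx\theta(s)\theta(t)\overline{\theta(s+t)}\,\omega^{B(s,t)}.\]
\end{lemma}

\begin{proof}
Define unitary operators on $\ell^2(V)$ by $R_s\delta_r=\mu(r,s)\delta_{r+s}$. In the normalized Hilbert--Schmidt norm, $R_tR_s\approx\mu(s,t)R_{s+t}$. Apply Lemma~\ref{correction} to the unitary group modulo scalars. We obtain unitaries $R'_s\approx R_s$ and a circle-valued $\mu'$ with $\|R'_tR'_s-\mu'(s,t)R'_{s+t}\|=o(1)$ for all $s,t$. Hence $\mu'\approx\mu$, and associativity gives
\[\mu'(s,t)\mu'(r,s+t)=e(\eta(r,s,t))\,\mu'(r,s)\mu'(r+s,t)\]
with $\eta$ real and uniformly $o(1)$. The expression
\[\eta(s,t,u)-\eta(r+s,t,u)+\eta(r,s+t,u)-\eta(r,s,t+u)+\eta(r,s,t)\]
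is an integer, so it vanishes. Averaging over $u$ shows that $\mu''(s,t)=\mu'(s,t)e(\ex_u\eta(s,t,u))$ satisfies the cocycle equation exactly. Also $\mu''\approx\mu$.

The quotient $\mu''(s,t)/\mu''(t,s)$ is an alternating bicharacter, so it equals $\omega^{B(s,t)-B(t,s)}$ for some bilinear $B$. Then $\mu''\omega^{-B}$ is a symmetric cocycle. It defines an abelian extension of $V$ by the circle, which splits because the circle is divisible. Therefore it has the form $\theta(s)\theta(t)\overline{\theta(s+t)}$.
\end{proof}

\head{Uniform sets.} Let $Y_i\subseteq X_i$ be invariant and let $A_i\subseteq Y_i$ have relative density $\alpha_i>0$. Write $Y=Y_1\times Y_2\times Y_3$, $A=A_1\times A_2\times A_3$ and $f_i=1_{A_i}-\alpha_i$. We say that the sets $A_i\subseteq Y_i$ are \emph{uniform} if, for each $i$ and every fixed $C\ge0$,
\begin{equation}\label{uniform}
\ex_{t\in V}\Big|\ex_{x\in Y_i}f_i(x)f_i(x+t)\Big|^2=o\big((\alpha_1\alpha_2\alpha_3)^C\big).
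\end{equation}
A \emph{configuration} consists of some points from each $Y_i$ and some shifts from $V$, such that $x+t\in A_i$ for each of its points $x\in Y_i$ and each of its shifts $t$. A \emph{generic} configuration is a uniformly random one with prescribed, fixed numbers of points and shifts.

\begin{lemma}\label{counting}
Suppose that the sets $A_i\subseteq Y_i$ are uniform. If we delete some points or shifts from a generic configuration, the result is within $o(1)$ of a generic configuration in total variation.
\end{lemma}

\begin{proof}
The left side of~\eqref{uniform} is the fourth power of the box norm of $f_i(x+t)$ on $Y_i\times V$. Impose any fixed collection of conditions $x+t\in A_i$ on independent uniform points and shifts. Replacing the indicators by the $\alpha_i$ one at a time shows that the conditions hold with probability $1+o(1)$ times the corresponding product of densities. Apply this to the smaller configuration, to the larger one, and to two copies of the larger one glued along the smaller. By Chebyshev's inequality, almost all small configurations have almost the same number of extensions.
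\end{proof}

By translation we may take one shift to be $0$. For example, in a statement involving $x$, $x+s$ and $x+s+t$, the word `generic' refers to the points $x_1,x_2,x_3$ and the shifts $0,s,s+t$. Lemma~\ref{counting} allows us to use a generic relation inside any larger generic configuration. It also has the following consequences.
\begin{itemize}
\item Generic shifts are asymptotically uniform and independent.
\item A bounded invariant function has the same mean on $A$ as on $Y$, up to $o(1)$.
\item We may replace $V$ by a subspace of codimension $O(1)$. This preserves~\eqref{uniform}. It also preserves generic relations, since we condition on an event of probability $\Omega(1)$.
\end{itemize}

\begin{lemma}\label{regularity}
Let $A_i^0\subseteq X_i$ and $0<\varepsilon<1$. There are a subspace $U\le V$ of codimension at most $3\varepsilon^{-4}$ and partitions of each $X_i$ into at most $2/\varepsilon$ $U$-invariant sets, with the following property. If a part $Y_i$ has density at least $\varepsilon^2$, and $f_i$ is $1_{A_i^0}$ minus its mean on $Y_i$, then $\ex_{t\in U}|\ex_{x\in Y_i}f_i(x)f_i(x+t)|^2\le\varepsilon^2$.
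\end{lemma}

\begin{proof}
For a character $\xi$ of $U$, let $h_\xi$ be the projection of $h$ to the $\xi$-eigenspace of $U$, and write $h_0$ for the invariant part. Start with $U=V$. If $\|(1_{A_i^0})_\xi\|_2^2>\varepsilon^4$ for some $i$ and some non-trivial $\xi$, replace $U$ by $\ker\xi$. This increases $\sum_i\|(1_{A_i^0})_0\|_2^2$ by more than $\varepsilon^4$, so it happens at most $3\varepsilon^{-4}$ times.

Now partition $X_i$ according to the value of $(1_{A_i^0})_0$, using intervals of length $\varepsilon$. For a part of density at least $\varepsilon^2$, we have $\|(f_i)_\xi\|^2\le\varepsilon^2$ in $L^2(Y_i)$ for every $\xi$, including the trivial one. The quantity to be bounded is $\sum_\xi\|(f_i)_\xi\|^4\le\varepsilon^2$.
\end{proof}

\head{Symmetries of tensors.} Let $E_1,E_2,E_3$ be non-zero finite-dimensional Hilbert spaces. A trilinear form $T$ on their product is \emph{concise} if fixing any one argument at a non-zero vector leaves a non-zero bilinear form. Its \emph{symmetry group} $K$ consists of the triples $g=(g^{(1)},g^{(2)},g^{(3)})$ of unitary operators that preserve $T$. This is a compact Lie group. If $T$ is concise, any two components of $g\in K$ determine the third.

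\begin{lemma}\label{tensor}
Let $W_0\in\ell^2\otimes\ell^2\otimes\ell^2$ be non-zero. There are finite-dimensional subspaces $E_i\le\ell^2$, with orthogonal projections $\Pi_i$, such that $T(v_1,v_2,v_3)=\langle v_1\otimes v_2\otimes v_3,W_0\rangle$ is concise on $E_1\times E_2\times E_3$ and the following holds. If $R^1,R^2,R^3$ are contractions of $\ell^2$ with
\[\|(R^1\otimes R^2\otimes R^3)W_0-W_0\|=o(1),\]
then $(\Pi_iR^i|_{E_i})_{i=1}^3$ is within $o(1)$ of the symmetry group of $T$.
\end{lemma}

\begin{proof}
Flattening $W_0$ along the $i$th factor gives a Hilbert--Schmidt operator $M_i$ with values in $\ell^2$. Put $P_i=M_iM_i^*$, and let $E_i'$ be the span of the eigenvectors of $P_i$ with eigenvalue at least $\tau$. Fix $\tau>0$ so small that the projection $W_1$ of $W_0$ to $E_1'\otimes E_2'\otimes E_3'$ is non-zero. Let $E_i\le E_i'$ be the smallest subspaces with $W_1\in E_1\otimes E_2\otimes E_3$. Then $T$ is concise.

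The contractions are compact in the weak operator topology. Approximating $W_0$ by finite sums of product tensors shows that any limit of our triples fixes $W_0$. It is therefore enough to treat triples that fix $W_0$ exactly.

In that case, dropping the index $i$, we have $M=RMC$ for a contraction $C$. Hence $\|RM\|_{\rm HS}=\|M\|_{\rm HS}$, so $R$ is isometric on the range of $M$ and $R^*RP=P$. Moreover $P\le RPR^*$, and the two sides have the same trace, so they are equal. It follows that $PR=RPR^*R=RP$. Thus each $R^i$ commutes with the projection to $E_i'$ and is unitary on $E_i'$. The triple then fixes $W_1$, and consequently preserves the spaces $E_i$ and the form $T$.
\end{proof}

\section{From approximate symmetries to obstructions}

The following proposition is the core of the paper. It says that if translations act on the structured part of $F$ through the symmetries of a fixed form, then $F$ correlates with an obstruction.

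\begin{proposition}\label{core}
Let $T$ be a fixed concise form on $E_1\times E_2\times E_3$, with symmetry group $K$. Suppose that for each $m$ we have spaces $V\le X$ as above, an invariant function $F\colon X\to\D$, uniform sets $A_i\subseteq Y_i$, maps $\phi_i\colon X\to E_i$ of size $O(1)$ with $\phi_i$ independent of $x_i$, and elements $\gamma_t(x)\in K$. Assume that, with generic variables in \textbf{\emph{(i)}}--\textbf{\emph{(iii)}},
\begin{itemize}
\item[\textbf{(i)}] $\gamma_t^{(i)}(x)\approx\gamma_t^{(i)}(x')$, where $x'$ is obtained from $x$ by replacing $x_i$ with another point $y_i$;
\item[\textbf{(ii)}] $\gamma_{s+t}(x)\approx\gamma_t(x+s)\gamma_s(x)$;
\item[\textbf{(iii)}] $\phi_i(x+t)\approx\gamma_t^{(i)}(x)\phi_i(x)$;
\item[\textbf{(iv)}] $|\ex_{x\in A}F(x)\,T(\phi_1(x),\phi_2(x),\phi_3(x))|\ge\Omega(1)$.
\end{itemize}
Then $\corr_V(F1_Y)\ge\Omega(|Y|/|X|)$ along a subsequence.
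\end{proposition}

\begin{proof}
By Lemma~\ref{subspace} and the remarks after Lemma~\ref{counting}, we are free to replace $V$ by a subspace of codimension $O(1)$.

Let $N_j=\{g\in K\colon g^{(j)}=1\}$. These are closed normal subgroups of $K$. By conciseness any two of them intersect trivially, so they commute with each other. Put $N=N_1N_2N_3$, again a closed normal subgroup.

\begin{claim}\label{splitting}
After passing to a subspace of codimension $O(1)$, there are $\nu^j_t(x_j)\in N_j$ such that $\gamma_t(x)\approx\nu_t^1(x_1)\nu_t^2(x_2)\nu_t^3(x_3)$ for generic $x,t$.
\end{claim}

\begin{proof}
Take a generic configuration with points $x_j,y_j\in Y_j$ and shifts $0,t$. Consider
\[\gamma_t(x_1,x_2,x_3)\,\gamma_t(y_1,x_2,x_3)^{-1}.\]
By \textbf{(i)} its first component is approximately $1$, so it is close to $N_1$. Replacing $x_2$ by $y_2$ leaves its first two components approximately unchanged. Two components determine the third, so the whole element is approximately unchanged. The same holds when we then replace $x_3$ by $y_3$. Hence
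\[\gamma_t(x_1,x_2,x_3)\approx n_1(t,x_1,y)\,\gamma_t(y_1,x_2,x_3)\]
for some $n_1(t,x_1,y)\in N_1$. Arguing in the same way with the other two variables gives
\[\gamma_t(x)\approx n_1(t,x_1,y)\,n_2(t,x_2,y)\,n_3(t,x_3,y)\,\gamma_t(y),\qquad n_j\in N_j.\]
Given $t$, the triples $x$ and $y$ are independent, so we may fix the best $y$ for each $t$. We obtain $\gamma_t(x)\approx\nu_t^1(x_1)\nu_t^2(x_2)\nu_t^3(x_3)\kappa_t$ with $\kappa_t\in K$.

By \textbf{(ii)}, the map $t\mapsto\kappa_tN$ is an approximate homomorphism into the compact Lie group $K/N$. Lemma~\ref{hom} gives a subspace of codimension $O(1)$ on which $\kappa_t$ is close to $N$ on average. Pass to this subspace and absorb $\kappa_t$ into the three factors.
\end{proof}

Next we reduce the failure of each $\nu^j$ to be a cocycle to a single scalar. Put
\[c^j=\nu^j_{s+t}(x_j)^{-1}\nu^j_t(x_j+s)\nu^j_s(x_j).\]
By \textbf{(ii)} we have $c^1c^2c^3\approx1$. Since $c^j$ involves only $x_j$, replacing $x_j$ by another point leaves $c^j$ approximately unchanged. Thus $(c^1,c^2,c^3)\approx\lambda(s,t)$ for some function $\lambda$ with values in the compact group
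\[Z=\{(z_1,z_2,z_3)\in N_1\times N_2\times N_3\colon z_1z_2z_3=1\}.\]
For $z\in Z$, the element $z_j$ lies in both $N_j$ and $N_{j+1}N_{j+2}$, so it is central in $N$. In particular $Z$ is abelian.

Let $Z$ act on $E_i$ by $z\mapsto z_{i+1}^{(i)}=(z_{i+2}^{(i)})^{-1}$. Decompose $E_i$ into eigenspaces $E_i^\chi$, indexed by characters $\chi$ of $Z$. These are preserved by $N$. On $E_1^{\chi_1}\otimes E_2^{\chi_2}\otimes E_3^{\chi_3}$ the element $z_j$ acts by the scalar $\chi_{j-1}(z)\overline{\chi_{j+1}(z)}$. Since $z_j$ preserves $T$, the form vanishes on this product unless $\chi_1=\chi_2=\chi_3$. So $T$ is a finite sum of forms $T_\chi$ on $E_1^\chi\times E_2^\chi\times E_3^\chi$. Along a subsequence, one fixed $T_\chi$ satisfies \textbf{(iv)}.

We replace $E_i$ by $E_i^\chi$, $T$ by $T_\chi$, and $\phi_i$ by its projection. Conciseness will not be needed again. For $|\zeta|=1$, let $[\zeta]_j$ act as $\zeta$ on $E_{j-1}$, as $\bar\zeta$ on $E_{j+1}$, and trivially on $E_j$. We replace $N_j$ by the group generated by its restriction to the new spaces and the elements $[\zeta]_j$. The $N_j$ are still commuting compact Lie groups that preserve $T$, and $N_j$ acts trivially on $E_j$. With $\mu=\chi\circ\lambda$ we now have
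\begin{align}
\phi_i(x+t)&\approx\nu_t^1(x_1)\nu_t^2(x_2)\nu_t^3(x_3)\,\phi_i(x),\label{action}\\
\nu_t^j(x_j+s)\nu_s^j(x_j)&\approx\nu^j_{s+t}(x_j)\,[\mu(s,t)]_j.\label{projective}
\end{align}

Expand $\nu^j_t(x_j+r+s)\nu^j_s(x_j+r)\nu^j_r(x_j)$ in two ways using~\eqref{projective}. This shows that $\mu$ satisfies the hypothesis of Lemma~\ref{cocycle}, which provides $\theta$ and $B$. Multiplying each $\nu^j_t$ by $[\overline{\theta(t)}]_j$ does not affect~\eqref{action}, because $[\zeta]_1[\zeta]_2[\zeta]_3=1$. Hence we may assume that $\mu=\omega^B$ in~\eqref{projective}.

\begin{claim}\label{exact}
After passing to a subspace of codimension $O(1)$, for each $j$ there are
\begin{itemize}
\item a quadratic phase $\sigma_j$ on $V\times X_j$ with $\sigma_j(t,x+s)\sigma_j(s,x)=\sigma_j(s+t,x)\,\omega^{B(s,t)}$ identically,
\item a map $g_j\colon A_j\to N_j$,
\item homomorphisms $D_{j,x}\colon V\to N_j$, depending only on the orbit of $x\in X_j$,
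\end{itemize}
such that, for generic $x\in A_j$ and $t$,
\[\nu^j_t(x)\approx[\sigma_j(t,x)]_j\;g_j(x+t)\,D_{j,x}(t)\,g_j(x)^{-1}.\]
\end{claim}

\begin{proof}
We drop the index $j$ from $\nu$ and $[\,\cdot\,]$. Let $S\le V$ be the subspace that acts trivially on $X_j$.

In each orbit meeting $A_j$, choose the point $o\in A_j$ at which the mean error in~\eqref{projective} is least, and call this error $\varepsilon(o)$. When the orbits are weighted as in a generic configuration, $\varepsilon(o)$ has mean $o(1)$. We may therefore discard orbits of total weight $o(1)$, and assume that $\varepsilon(o)=o(1)$ uniformly. Fix one remaining orbit and put $g(s)=\nu_s(o)$. For $s,s'$ independent and uniform in the $S$-invariant set $\{s\colon o+s\in A_j\}$, we have
\begin{equation}\label{cone}
\nu_{s'-s}(o+s)\approx g(s')\,[\omega^{B(s,s'-s)}]\,g(s)^{-1}.
\end{equation}
For any $k\in S$, replacing $(s,s')$ by $(s+k,s'+k)$ changes neither the distribution nor the left side. Comparing the two right sides shows that $g(s)^{-1}g(s+k)[\omega^{B(k,s)}]$ is approximately independent of $s$. So there is $h\colon S\to N_j$ such that, uniformly in $k,k'\in S$,
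\begin{equation}\label{stabilizer}
g(s+k)\approx g(s)h(k)[\omega^{-B(k,s)}],\qquad h(k+k')\approx h(k)h(k')[\omega^{-B(k',k)}].
\end{equation}
The second relation follows by applying the first one twice.

Apply Lemma~\ref{hom} to $h$ modulo the central circle $\{[\zeta]\}$. We get a subspace $S'\le S$ of codimension $O(1)$ on which $h$ is approximately central. Interchanging $k$ and $k'$ in~\eqref{stabilizer} gives $B(k,k')=B(k',k)$ for almost all pairs in $S'$, and hence, by bilinearity, for all pairs. Do this for each $j$, and pass to a subspace of $V$ of codimension $O(1)$ that meets each $S$ inside the corresponding $S'$. We may thus assume that $B$ is symmetric on $S$.

As at the end of the proof of Lemma~\ref{cocycle}, there is now $\vartheta\colon S\to\mathbb R/\mathbb Z$ with
\[e\big(\vartheta(k)+\vartheta(k')-\vartheta(k+k')\big)=\omega^{B(k,k')}.\]
This identity implies that $\vartheta$ is quadratic. Write $V=S\oplus V'$ and $t=k+t'$ accordingly. Choose a linear map $\pi\colon X_j\to V'$ with $\pi(x+t)=\pi(x)+t'$, and define
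\[\sigma_j(t,x)=e(\vartheta(k))\,\omega^{B(\pi(x),t)-B(k,\pi(x)+t')}.\]
If $s=k_0+s'$, then $\sigma_j(t,x+s)\sigma_j(s,x)/\sigma_j(s+t,x)$ equals $\omega$ raised to the power
\[B(k_0,k)+B(s',t)+B(k_0,t')=B(s,t),\]
as required.

Consequently $\nu_t(x)[\overline{\sigma_j(t,x)}]$ satisfies~\eqref{projective} with $\mu=1$. Repeat the derivation of~\eqref{cone} and~\eqref{stabilizer} for this function, with $B=0$. On each remaining orbit, $h$ is now an approximate homomorphism into $N_j$. By Lemma~\ref{hom} it is close to a homomorphism, uniformly over these orbits. Extend that homomorphism to $D\colon V\to N_j$ by making it trivial on $V'$. By~\eqref{stabilizer}, $g(s)D(s)^{-1}$ is approximately $S$-invariant, so it is approximately a function $g_j(o+s)$ of the point $o+s$. Substituting in~\eqref{cone} gives the claim. On all other orbits we take $D$ and $g_j$ to be trivial.
\end{proof}

It remains to assemble the obstruction. Put
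\[\tau_i(t,x)=\sigma_{i+1}(t,x_{i+1})\overline{\sigma_{i+2}(t,x_{i+2})}.\]
The factors $\omega^B$ cancel, so $\tau_i(s+t,x)=\tau_i(t,x+s)\tau_i(s,x)$. Also $\tau_1\tau_2\tau_3=1$.

Since $V\cap X_i=0$, there is a linear map $\ell_i\colon X\to V$ that is independent of $x_i$ and is the identity on $V$. Define $q_i$ by $e(q_i(x))=\tau_i(\ell_i(x),x-\ell_i(x))$. Then $q_i$ is quadratic and independent of $x_i$, and $e(q_i(x+t))=\tau_i(t,x)e(q_i(x))$. In particular $Q=q_1+q_2+q_3$ is an invariant quadratic.

Abbreviate $D_{j,x_j}$ to $D_j$ and $\ell_i(x)$ to $\ell_i$, and set
\[w_i(x)=e(-q_i(x))\,D_{i+1}(\ell_i)^{-1}D_{i+2}(\ell_i)^{-1}\,g_{i+1}(x_{i+1})^{-1}g_{i+2}(x_{i+2})^{-1}\,\phi_i(x).\]
By~\eqref{action} and Claim~\ref{exact}, $w_i(x+t)\approx w_i(x)$ for generic $x,t$. Let $u_i(x)$ be the mean of $w_i(x+t)$ over all $t$ with $x_{i+1}+t\in A_{i+1}$ and $x_{i+2}+t\in A_{i+2}$, or $0$ if there is no such $t$. Then $u_i$ is bounded, exactly invariant and independent of $x_i$. By Lemma~\ref{counting}, $u_i\approx w_i$ on $A$.

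The form $T$ is preserved by $g_j(x_j)$ and by $D_j(\ell_{j+1})$. Hence, for $x$ uniform in $A$,
\[T(\phi_1,\phi_2,\phi_3)\approx\Phi:=e(Q)\,T\big(D_2(\ell_1-\ell_3)u_1,\;D_3(\ell_2-\ell_1)u_2,\;D_1(\ell_3-\ell_2)u_3\big).\]
The differences $\ell_i-\ell_j$ are invariant, so $\Phi$ is invariant. Its correlation with $F$ on $Y$ is therefore $\Omega(1)$, by \textbf{(iv)} and Lemma~\ref{counting}.

Finally, on $E_{j-1}$ we have a spectral decomposition $D_j(t)=\sum_{a=1}^{\dim E_{j-1}}\omega^{\xi_a(t)}P_a$. The linear forms $\xi_a$ and the orthogonal projections $P_a$, some possibly zero, depend only on the orbit of $x_j$. The function $L_j=\xi_a(\ell_{j-1}-\ell_{j+1})$ is invariant, and is affine once $x_j$ is fixed. The function $P_au_{j-1}$ is invariant and independent of $x_{j-1}$. Expanding $T$ in coordinates therefore writes $\Phi$ as a combination of $O(1)$ $V$-obstructions with coefficients $O(1)$. One of them has correlation $\Omega(1)$ with $F$ on $Y$.
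\end{proof}

\section{Proof of the inverse theorem}

We now show that the hypotheses of Proposition~\ref{core} can always be arranged. We use the following standard properties of ultraproducts of finite sets with their Loeb measures $\mathbb P$ (see~\cite{ES,Keisler}). Fubini's theorem holds on products. A measurable set differs from an internal set by a null set. A measurable map to a compact metric space is almost everywhere the standard part of an internal map, and the integral of a bounded internal function is the limit of the finite averages.

\begin{proof}[Proof of Theorem~\ref{main}]
The eighth power of the norm is an average over the cosets of $H_1+H_2+H_3$. A proportion at least $\delta^8/2$ of these cosets carry norm at least $\delta/2$. Obstructions, including their constant phases, can be chosen separately on each coset. So we may assume that $G=H_1+H_2+H_3$. Put
\[X_i=H_i,\qquad V=\{x\in X\colon x_1+x_2+x_3=0\},\qquad F(x)=f(x_1+x_2+x_3).\]
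Then $F$ is invariant, its box norm equals $\|f\|_{\U(H_1,H_2,H_3)}$, and we need a lower bound for $\corr_V(F)$.

Suppose that no such bound exists. Take a sequence of examples with box norm at least $\delta$ and $\corr_V(F)\to0$, and form their ultraproduct along a non-principal ultrafilter. We keep the notation $X,V,F$, and write $h^t(x)=h(x+t)$. Let $\mathcal A_i$ be the $\sigma$-algebra of measurable sets that do not depend on $x_i$. Let $\B$ be generated by the sets that depend on a single coordinate, and $\B_i$ by those that depend on a single coordinate other than $x_i$. Translations preserve all of these $\sigma$-algebras.

For bounded $\mathcal A_i$-measurable functions $a_i$ we have
\begin{equation}\label{independence}
\ex(a_1a_2a_3\mid\B)=\ex(a_1\mid\B_1)\ex(a_2\mid\B_2)\ex(a_3\mid\B_3).
\end{equation}
Indeed, suppose that $\ex(a_1\mid\B_1)=0$. For fixed $x_1$, the function $a_2a_3$ is a function of $x_2$ times a function of $x_3$. By Fubini's theorem, $a_1a_2a_3$ is then orthogonal to all products of functions of one coordinate. Thus we may replace each $a_i$ in turn by its conditional expectation. The identity extends to non-negative functions by monotone convergence, and hence to square-integrable ones.

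\head{A tensor at each point.} Let $F'=\ex(F\mid\mathcal A_1\vee\mathcal A_2\vee\mathcal A_3)$. The box norm of $F$ is positive, so $F'\ne0$. The function $\overline{F'}$ is an $L^2$ limit of finite sums of products $a_1a_2a_3$ as above.

For each $i$, apply the Gram--Schmidt process relative to $\B_i$ to the countably many functions $a_i$ involved, putting $0$ wherever a conditional norm vanishes. Each resulting function is bounded in modulus by a finite $\B_i$-measurable function. Splitting it along the integer level sets of this bound, we obtain bounded $\mathcal A_i$-measurable functions $b_{i,1},b_{i,2},\dots$. They are conditionally orthogonal over $\B_i$, and each $\ex(|b_{i,a}|^2\mid\B_i)$ takes only the values $0$ and $1$. By~\eqref{independence},
\[F'=\sum_{a,a',a''}W_{aa'a''}\,\overline{b_{1,a}b_{2,a'}b_{3,a''}},\qquad\text{where}\quad W_{aa'a''}=\ex(F\,b_{1,a}b_{2,a'}b_{3,a''}\mid\B).\]
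By Bessel's inequality, $W$ is a $\B$-measurable map into the unit ball of $\ell^2\otimes\ell^2\otimes\ell^2$. It is non-zero with positive probability.

For $t\in V$, let $R^i_t(x)$ be the matrix with entries $\ex(b_{i,a}^t\overline{b_{i,a'}}\mid\B_i)(x)$. By the conditional Cauchy--Schwarz inequality it is a contraction of $\ell^2$, almost everywhere. Since $F^t=F$, we have
\[W_{aa'a''}^t=\ex(F'\,b_{1,a}^tb_{2,a'}^tb_{3,a''}^t\mid\B).\]
Inserting the expansion of $F'$ and using~\eqref{independence}, we get
\begin{equation}\label{transport}
W(x+t)=\big(R_t^1(x)\otimes R_t^2(x)\otimes R_t^3(x)\big)W(x)\qquad\text{almost everywhere.}
\end{equation}

The $R_t^i(x)$ may be chosen jointly measurable in $(t,x)$. To see this, let $h(t,y,z)$ be bounded and measurable. Let $h'$ be its conditional expectation on the $\sigma$-algebra generated by functions of $(t,y)$ and functions of $(t,z)$. By Fubini's theorem, $\ex_t\|(h-h')(t,\cdot,\cdot)\|_\square^4=0$. So, for almost every $t$, the slice of $h'$ is the conditional expectation of the slice of $h$ on functions of $y$ and functions of $z$.

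Choose $W_0\ne0$ in the essential range of $W$. Let $E_i,\Pi_i,T$ be given by Lemma~\ref{tensor}, and let $K$ be the symmetry group of $T$. These objects are now fixed. With $(\delta_a)$ the standard basis of $\ell^2$, define
\[\phi_i=\sum_ab_{i,a}\,\Pi_i\delta_a,\qquad r_t^i=\Pi_iR_t^i|_{E_i}=\ex(\phi_i^t\phi_i^*\mid\B).\]
The series converges in $L^2$, and $\ex(|\phi_i|^2\mid\B)\le\dim E_i$. Writing $W_1=(\Pi_1\otimes\Pi_2\otimes\Pi_3)W_0\ne0$, we have
\begin{equation}\label{pairing}
\ex\big(F\,T(\phi_1,\phi_2,\phi_3)\mid\B\big)=\langle W,W_1\rangle.
\end{equation}
Let $\gamma_t(x)$ be a point of $K$ nearest to $(r_t^1(x),r_t^2(x),r_t^3(x))$, chosen by a Borel rule.

\head{Localization.} For each large $m$, the set $\Sigma=\{x\colon\|W(x)-W_0\|\le1/m\}$ belongs to $\B$ and has positive measure. It can be approximated by finite disjoint unions of internal product sets. Hence there is an internal product set $A^0=A_1^0\times A_2^0\times A_3^0$ of positive measure in which $\Sigma$ has relative measure at least $1-1/m$.

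Put $\beta=\mathbb P(A^0)/m$ and apply Lemma~\ref{regularity} in each finite example with $\varepsilon=\beta^m$. This gives an internal subspace $U$ of finite codimension and finite internal partitions of the $X_i$. Choose a random point of $A^0$, let $Y_i$ be the part containing its $i$th coordinate, and put $A_i=A_i^0\cap Y_i$. With probability $1-O(1/m)$, each $Y_i$ has measure greater than $\varepsilon^2$ and each $A_i$ has relative density at least $\beta$. With probability at least $1/2$, the set $\Sigma$ has relative measure at least $1-2/m$ in $A$. Fix a choice with all these properties.

As $m\to\infty$, the sets $A_i\subseteq Y_i$ are uniform with respect to $U$. Generic shifts are now taken from $U$. Lemma~\ref{counting} applies, since all these sets are internal.

\head{Checking the hypotheses.} For generic $x,t$, both $x$ and $x+t$ lie in $\Sigma$ with probability $1-o(1)$. By~\eqref{transport} and Lemma~\ref{tensor}, $r_t^i(x)\approx\gamma_t^{(i)}(x)$. This gives condition \textbf{(i)} of Proposition~\ref{core}, because $r^i_t$ does not depend on $x_i$.

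Next,
\begin{equation}\label{defect}
\ex\big(|\phi_i^t-\gamma_t^{(i)}\phi_i|^2\bigm|\B\big)\le2\dim E_i-2\operatorname{Re}\operatorname{tr}\big(r_t^i\,\gamma_t^{(i)*}\big)\approx0.
\end{equation}
For fixed $t$, the condition $x,x+t\in A$ is $\B$-measurable, so \textbf{(iii)} follows. We also have
\[r_t^i(x+s)-r_{s+t}^i(x)\gamma_s^{(i)}(x)^*=\ex\big(\phi_i^{s+t}\,(\phi_i^s-\gamma_s^{(i)}\phi_i)^*\bigm|\B\big)(x).\]
The right side is approximately $0$ by~\eqref{defect} and the Cauchy--Schwarz inequality. This proves \textbf{(ii)}. By~\eqref{pairing}, the average in \textbf{(iv)} tends to $\langle W_0,W_1\rangle=\|W_1\|^2>0$.

We still have to make the $\phi_i$ bounded. Given $\zeta>0$, some partial sum $\phi_i'$ of the series for $\phi_i$ satisfies $\ex(|\phi_i-\phi_i'|^2\mid\B)\le\zeta^2$ almost everywhere. These partial sums are bounded by a constant $M$ that does not depend on $m$. Replace $\phi_i$ by its nearest point in the ball of radius $M$. This operation is $1$-Lipschitz and commutes with unitary maps, so it preserves \textbf{(iii)}. It moves $\phi_i$ by at most $|\phi_i-\phi_i'|$, so by~\eqref{independence} it changes the average in \textbf{(iv)} by $O(\zeta)$. A small fixed $\zeta$ therefore preserves \textbf{(iv)}.

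Finally we return to finite spaces. For each $m$, represent $\phi_i$ and $\gamma$ by internal maps. Conditions \textbf{(i)}--\textbf{(iv)} and~\eqref{uniform} concern averages over internal sets of positive measure. They therefore hold, up to arbitrarily small additional errors, for almost all examples in our sequence, in the sense of the ultrafilter. The indicator $1_Y$ can be absorbed into a $U$-obstruction, so Lemma~\ref{subspace} gives
\[\corr_U(F1_Y)\le\corr_U(F)\le p^{6\operatorname{codim}U}\corr_V(F).\]
For fixed $m$ the right side tends to $0$ along the sequence, whereas $|Y|/|X|$ has a positive limit. So for each $m$ we can select a finite example that satisfies the hypotheses and has $\corr_U(F1_Y)\le|Y|/(m|X|)$. This contradicts Proposition~\ref{core}, applied with $U$ in place of $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{plane}]
Any two of the subspaces span $G$, so the $L_i$ in Theorem~\ref{main} are affine and can be absorbed into $Q$. The factors $u_i$ are functions of $y$, of $x$ and of $x-y$. Since $Q$ is quadratic,
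\[e\big(Q(x,y)-Q(x,0)-Q(0,y)+Q(0,0)\big)=\omega^{B(x,y)}\]
for a bilinear form $B$. The remaining terms can be absorbed into $a$ and $b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{patterns}]
Substitute $x=z+M_1d_1+M_2d_2+M_3d_3$ and $d=-(d_1+d_2+d_3)$, with all variables uniform. The factor involving $f_i$ does not depend on $d_i$ for $i=1,2,3$. Three applications of the Cauchy--Schwarz inequality give $\|f_0\|_{\U(H_1,H_2,H_3)}\ge\delta$, and Theorem~\ref{main} applies.
\end{proof}

To see that the bilinear form in Theorem~\ref{plane} is needed, let $n$ be even and choose $B$ so that $B(s,t)-B(t,s)$ is non-degenerate. The function $\omega^{B(x,y)}$ has norm $1$. The operators $R_sh(y)=\omega^{B(s,y)}h(y+s)$ form a projective representation whose irreducible components have dimension $p^{n/2}$. On each component they are orthonormal for the normalized trace. Hence $\ex_sc(s)R_s$ has operator norm at most $p^{-n/4}$ whenever $|c|\le1$. Substituting $x=y+s$, we conclude that $\omega^{B(x,y)}$ has correlation at most $p^{-n/4}$ with every product $a(x)b(y)c(x-y)$ of $\D$-valued functions.

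\end{document}
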